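\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Mod}{{\rm Mod}}
\newcommand{\Aut}{{\rm Aut}^+}
\newcommand{\cZ}{\mathcal{Z}}
\parskip=\medskipamount

\begin{document}
\title{Bounded cohomology, laminations and surface bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that all Miller--Morita--Mumford classes of surface bundles are
bounded, which answers a question of Morita. In genus $g$ the Gromov norm
of the $n$-th class is at most $6^n(2g-2)$. As a consequence, these classes
satisfy Milnor--Wood inequalities, and in the stable range every real
cohomology class of the mapping class group is bounded.
\end{abstract}

\maketitle

\section{Introduction}

A real cohomology class $\beta\in H^k(\Gamma,\R)$ of a group $\Gamma$ is
called \emph{bounded} if it is represented by a bounded $\Gamma$-invariant
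cocycle $\Gamma^{k+1}\to\R$. Its \emph{Gromov norm} $\|\beta\|$ is the
infimum of the supremum norms of such cocycles. Let $B$ be a closed oriented
$k$-manifold with simplicial volume $\|B\|$. For every homomorphism
$\rho:\pi_1(B)\to\Gamma$ we then have \cite{Gr82}
\begin{equation}\label{duality}
|\langle\rho^*\beta,[B]\rangle|\leq\|\beta\|\,\|B\|.
\end{equation}
For the Euler class of flat circle bundles this is the Milnor--Wood
inequality.

Let $S$ be a closed oriented surface of genus $g\geq2$ with fundamental
group $\Pi$. The \emph{mapping class group} $\Mod(S)$ and the group
$\Aut(\Pi)$ of orientation preserving automorphisms of $\Pi$ form an exact
sequence
\begin{equation}\label{universal}
1\to\Pi\to\Aut(\Pi)\xrightarrow{\,p\,}\Mod(S)\to1.
\end{equation}
On classifying spaces, $p$ induces the universal oriented $S$-bundle. Let
$e$ be the Euler class of its vertical tangent bundle and let $p_!$ denote
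integration over the fibre. The \emph{Miller--Morita--Mumford classes}
\cite{Mi86,Mo87,Mu83} are
\[\kappa_n=p_!(e^{n+1})\in H^{2n}(\Mod(S),\R)\qquad(n\geq1).\]
By the theorem of Madsen and Weiss \cite{MW07}, they freely generate the
stable real cohomology of the mapping class group.

Morita \cite{Mo88} proved that $e$ is bounded and that every $\kappa_n$
vanishes on amenable subgroups, as bounded classes do. The question whether
all $\kappa_n$ are bounded goes back to this work. For odd $n$ the answer is
known. In this case $\kappa_n$ is a characteristic class of the flat
symplectic bundle with fibre $H^1(S,\R)$ \cite{Mo87,Mu83}, and Gromov's
theorem on flat bundles \cite{Gr82} applies. In large genus the even classes
are not polynomials in the odd ones, and to our knowledge the question has
remained open for all of them. We prove in Section 4:

\bigskip

{\bf Theorem A:} {\it For all $g\geq2$ and $n\geq1$ the class
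$\kappa_n\in H^{2n}(\Mod(S),\R)$ is bounded, and
\[\|\kappa_n\|\leq6^n(2g-2).\]}

\bigskip

The linear dependence on the genus is optimal (Proposition 5.4). We make no
such claim for the factor $6^n$; for surface bundles over surfaces a better
inequality is due to Kotschick \cite{K98}. Theorem A has the following
consequences, which are derived in Section 5.
\begin{enumerate}
\item Every monomial in the classes $\kappa_n$ satisfies a Milnor--Wood
inequality. In particular, the corresponding characteristic numbers vanish
over every base manifold with zero simplicial volume.
\item Over a fixed finite complex, and for a fixed fibre $S$, each integral
class $\kappa_n$ takes only finitely many values.
\item The natural map $H_b^k(\Mod(S),\R)\to H^k(\Mod(S),\R)$ is surjective
for $k\leq\frac23(g-1)$.
\end{enumerate}

The difficulty is that integration over the fibre does not preserve
boundedness. For example, the volume class of a closed hyperbolic mapping
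torus is bounded, and its fibre integral is a nonzero class in $H^1(\Z,\R)$.
Theorem A is the case $\alpha=e$ of the following result.

\bigskip

{\bf Theorem B:} {\it Let $1\to\Pi\to\Lambda\xrightarrow{p}\Gamma\to1$ be
any extension such that $\Lambda$ acts on $\Pi$ by orientation preserving
automorphisms, and denote again by $e$ the pull-back of the Euler class to
$\Lambda$. If $\alpha\in H^2(\Lambda,\R)$ is bounded, then for every
$n\geq1$ the class $p_!(e^n\cup\alpha)\in H^{2n}(\Gamma,\R)$ is bounded, and
\[\|p_!(e^n\cup\alpha)\|\leq6^n(4g-4)\|\alpha\|.\]}

\bigskip

Hamenst\"adt \cite{H05} describes the second bounded cohomology of $\Pi$ as
a Banach space of cross ratios, or equivalently of bounded cocycles, on the
circle at infinity. The Euler class corresponds to the cyclic order. Our
starting point is the action of $\Gamma$ on such a Banach space $\cZ$ of
$\Pi$-invariant $2$-cocycles. We construct a bounded $2$-cocycle $\Theta$ on
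$\Gamma$, with values in the operators on $\cZ$, which represents
multiplication by a multiple of $e$. Up to a constant, $\kappa_n$ is then a
matrix coefficient of the $n$-th cup power of $\Theta$.

In Section 2 we use a geodesic lamination to refine the orientation cocycle
of the circle. In Section 3 we compare the refinements given by two
laminations, using the singular flat metric which they span. The essential
point is that the comparison has norm at most $5/2$, no matter how far apart
the laminations are. The cocycle $\Theta$ is built from this in Section 4.

Several ingredients have predecessors. The cocycle of Section 2 is an
oriented version of the cocycles supported at the centre of a tripod used by
Monod and Shalom \cite{MS04}. The first identity in Lemma 4.2 is a discrete
form of the vanishing of cup products with the volume class, which was proved
by Bucher and Frigerio \cite{BF26}; see \cite{BM18,He20} for related results
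on free groups. Cutting lines into pieces which cancel along the legs of a
triangle is the idea behind Heuer's decompositions \cite{He20}, and the signs
of the slopes of saddle connections are the colours of veering
triangulations \cite{Gu16}.

\section{Laminations and the orientation cocycle}

For a set $Y$ let $C_q(Y)$ be the real vector space with basis $Y^{q+1}$,
equipped with the $\ell^1$-norm and the usual boundary operator $\partial$.
For $s,t\in Y$ we put
\[[s,t]=\tfrac12\bigl((s,t)-(t,s)\bigr)\in C_1(Y).\]
Then $[t,s]=-[s,t]$, $\partial[s,t]=t-s$ and $\|[s,t]\|\leq1$. A
\emph{$q$-cochain} on $Y$ is a map from $Y^{q+1}$ to a vector space. We write
$\delta$ for the homogeneous coboundary operator. The cup product of cochains
of degrees $k$ and $l$ is
\[(f\cup f')(y_0,\dots,y_{k+l})=f(y_0,\dots,y_k)\,f'(y_k,\dots,y_{k+l}),\]
and it satisfies $\delta(f\cup f')=\delta f\cup f'+(-1)^kf\cup\delta f'$.

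Fix a hyperbolic metric on $S$ and identify the Gromov boundary of $\Pi$ with
the oriented circle $S^1=\partial{\bf H}^2$. The group $\Aut(\Pi)$ acts on
$\Pi\cup S^1$ by homeomorphisms which preserve the orientation of $S^1$, and
inner automorphisms act on $S^1$ as deck transformations. The
\emph{orientation cocycle} $\omega$ takes the value $1$ on counterclockwise
ordered triples in $S^1$, the value $-1$ on clockwise ordered triples, and
the value $0$ on all other triples. The class $e$ is the Euler class of the
action of $\Aut(\Pi)$ on $S^1$ \cite{Mo88}. Hence the pull-back of $\omega$
under an orbit map represents $\pm2e$ (see \cite{F17}). The sign depends on
conventions and plays no role.

We call a point $a\in S^1$ \emph{generic} if a geodesic ray ending at $a$
defines a dense half-orbit of the geodesic flow of $S$. This is equivalent to
the following condition.
\begin{enumerate}
\item[$(*)$] For every $b\neq a$ and every pair $(a',b')$ of distinct points
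of $S^1$ there are $\gamma_k\in\Pi$ with
$(\gamma_ka,\gamma_kb)\to(a',b')$ and $\gamma_k^{-1}\to a$.
\end{enumerate}
The set $A\subset S^1$ of generic points is nonempty since the geodesic flow
is ergodic, and $(*)$ shows that it is invariant under $\Aut(\Pi)$.

A geodesic lamination $\lambda$ on $S$ will be called \emph{principal} if it
is minimal, carries a transverse measure, and has only ideal triangles as
complementary components. The support of almost every measured lamination is
principal, and $\Mod(S)$ acts on the set of principal laminations. By the
\emph{leaves} and the \emph{triangles} of $\lambda$ we mean the leaves and
the complementary components of its lift to ${\bf H}^2$. The group $\Pi$ acts
freely on the set $T_\lambda$ of triangles. A ray which is asymptotic to a
leaf accumulates only on $\lambda$, so no generic point is an endpoint of a
leaf.

The vertices of a triangle $P\in T_\lambda$ cut $S^1$ into three open arcs,
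the \emph{sectors} of $P$. For $a,b,c\in A$ define
\[\epsilon_P(a,b,c)=\begin{cases}
\omega(a,b,c)&\text{if $a,b,c$ lie in three different sectors of $P$,}\\
0&\text{otherwise.}\end{cases}\]
This is a cocycle on $A$, because it is the pull-back of $\omega$ under a map
which collapses each sector to one of its points.

\bigskip

{\bf Lemma 2.1:} {\it Let $\lambda$ be principal and let $a,b,c\in A$ be
pairwise distinct. Then there is exactly one $P\in T_\lambda$ with
$\epsilon_P(a,b,c)\neq0$.}

{\it Proof:} If $P\neq P'$, then two of the sectors of $P$ are contained in a
single sector of $P'$. This shows uniqueness.

Let $\mathcal L$ be the set of leaves which separate $a$ from $\{b,c\}$.
Since $a$ is generic, a ray ending at $a$ crosses leaves at a definite angle
at arbitrarily late times. Thus $\mathcal L$ is not empty. Each leaf in
$\mathcal L$ bounds an open arc containing $a$. These arcs are nested and
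miss $b$ and $c$, so their union is an open arc with two distinct endpoints.
As $\lambda$ is closed, these are the endpoints of a leaf $\ell$. They are
different from $b$ and $c$, and therefore $\ell\in\mathcal L$.

Every leaf close to $\ell$ also belongs to $\mathcal L$. By maximality,
$\ell$ is not a limit of leaves from the side facing $b$ and $c$. Hence
$\ell$ bounds a triangle $P$ on this side. Again by maximality, the other two
sides of $P$ do not belong to $\mathcal L$. This means that $a,b,c$ lie in
three different sectors of $P$. \qed

\bigskip

We obtain a cocycle
\[\epsilon_\lambda:A^3\to C_0(T_\lambda),\qquad
\epsilon_\lambda=\sum_{P\in T_\lambda}\epsilon_P\cdot P.\]
Its values have norm at most one, and
\begin{equation}\label{sum}
\sum_{P\in T_\lambda}\epsilon_P=\omega.
\end{equation}
The construction only uses the cyclic order of $S^1$, so it is equivariant
under $\Aut(\Pi)$. In particular $\epsilon_\lambda$ is $\Pi$-equivariant.

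\section{Flat geodesics and pairs of laminations}

Throughout this section $\lambda\neq\lambda'$ are principal laminations,
equipped with transverse measures. A nonzero measured lamination whose
intersection number with $\lambda$ vanishes has support $\lambda$. Thus no
nonzero measured lamination has zero intersection number with both $\lambda$
and $\lambda'$. By a theorem of Gardiner and Masur \cite{GM91}, there is then
a holomorphic quadratic differential, for some complex structure on $S$,
whose horizontal and vertical measured foliations correspond to $\lambda$ and
$\lambda'$. Let $X$ be the universal covering of $S$ with the singular
Euclidean metric of this differential, and let $Z\subset X$ be the discrete
set of zeros.

We use the following standard facts; see \cite{L83} for the passage between
foliations and laminations, and \cite{BH99} for ${\rm CAT}(0)$ spaces. Since
both laminations are principal, every zero has cone angle $3\pi$, and no
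saddle connection is horizontal or vertical. The three horizontal rays
issuing from a zero end at the vertices of a triangle of $\lambda$, and the
three vertical rays end at the vertices of a triangle of $\lambda'$. This
gives $\Pi$-equivariant identifications
\begin{equation}\label{identify}
T_\lambda=Z=T_{\lambda'}.
\end{equation}
The space $X$ is a hyperbolic ${\rm CAT}(0)$ space with boundary $S^1$, and
each point of $X$ is joined to each point of $S^1$ by a unique geodesic ray.
A path in $X$ is a geodesic if and only if it is straight away from $Z$ and
makes an angle of at least $\pi$ on both sides at each zero which it
traverses.

The six horizontal and vertical rays issuing from a zero $z$ divide $X$ into
six \emph{quadrants}, each with angle $\pi/2$ at $z$. Their endpoints divide
$S^1$ into six corresponding arcs. Number the quadrants counterclockwise by
$\Z/6\Z$ so that quadrant $0$ begins with a horizontal ray. The numbering is
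unique up to an even shift, which affects nothing below. For $a\in A$ let
$i_z(a)$ be the number of the arc containing $a$. Two different rays issuing
from $z$ cannot meet again once they have separated. Therefore the ray from
$z$ to $a$ starts into the interior of quadrant $i_z(a)$, and its initial
slope has the sign $(-1)^{i_z(a)}$. For $a,b\in A$ put
\[Z(a,b)=\{z\in Z\mid i_z(b)=i_z(a)+3\}.\]

\bigskip

{\bf Lemma 3.1:} {\it Any two distinct points $a,b\in A$ are joined by a
unique geodesic line $\ell(a,b)\subset X$. This line is a concatenation of
saddle connections, and $Z(a,b)$ is the set of zeros on $\ell(a,b)$ at which
the sign of the slope changes. The set $Z(a,b)$ accumulates at both $a$ and
$b$.}

{\it Proof:} Fix a zero $z_0$, and choose points $a',b'$ in the interiors of
two opposite arcs of $z_0$. Let $\gamma_k$ be as in $(*)$. For large $k$ the
zero $\gamma_k^{-1}z_0$ belongs to $Z(a,b)$, and these zeros converge to $a$.
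By symmetry, $Z(a,b)$ accumulates at $b$ as well.

Let $z\in Z(a,b)$. The rays from $z$ to $a$ and to $b$ are separated by two
full quadrants on either side. They make angles greater than $\pi$ on both
sides, so their union is a geodesic line. A second line from $a$ to $b$ would
bound a flat strip together with this one \cite[II.2.13]{BH99}, and the angle
at $z$ on the side of the strip would equal $\pi$. Thus the line is unique.
It contains all of $Z(a,b)$, and hence it is a concatenation of saddle
connections. None of these is horizontal or vertical.

Now let $z$ be any zero on $\ell(a,b)$. Both angles at $z$ are at least
$\pi$, which forces $i_z(b)-i_z(a)\in\{2,3,4\}$. The sign of the slope
changes at $z$ exactly if this difference is odd. \qed

\bigskip

For $a\neq b$ list the points of $Z(a,b)$ as $(z_j)_{j\in\Z}$, in their order
along $\ell(a,b)$ from $a$ to $b$. Let $\sigma_j\in\{\pm1\}$ be the sign of
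the slope between $z_j$ and $z_{j+1}$. Define the formal infinite chain
\[u(a,b)=\frac12\sum_{j\in\Z}\sigma_j\,[z_j,z_{j+1}],\]
and put $u(a,a)=0$. Then $u$ is $\Pi$-equivariant and $u(b,a)=-u(a,b)$. Each
zero occurs in at most two terms, so the boundary of $u(a,b)$ is defined.
Since $\sigma_{j-1}=-\sigma_j=(-1)^{i_{z_j}(a)}$, we have
\begin{equation}\label{boundary}
\partial u(a,b)=\sum_{z\in Z}\eta_z(a,b)\,z,\qquad
\eta_z(a,b)=\begin{cases}(-1)^{i_z(a)}&\text{if }z\in Z(a,b),\\
0&\text{otherwise.}\end{cases}
\end{equation}
Write $\epsilon_z$ and $\epsilon_z'$ for the cocycles of the triangles of
$\lambda$ and $\lambda'$ which correspond to $z$ under (\ref{identify}).

\bigskip

{\bf Lemma 3.2:} {\it For every $z\in Z$ we have
$\delta\eta_z=\epsilon_z-\epsilon_z'$.}

{\it Proof:} Up to endpoints, the sectors of the triangle of $\lambda$ are
the unions of the arcs with numbers $\{0,1\}$, $\{2,3\}$, $\{4,5\}$. For
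$\lambda'$ they are $\{1,2\}$, $\{3,4\}$, $\{5,0\}$. Both sides of the
equation are alternating, and
\[\delta\eta_z(a,b,c)=\eta_z(a,b)+\eta_z(b,c)+\eta_z(c,a).\]

Suppose first that no two of the points $a,b,c$ lie in opposite arcs. Then
$\delta\eta_z(a,b,c)=0$. Either the three points are contained in three
consecutive arcs, and then $\epsilon_z$ and $\epsilon_z'$ both vanish on
them. Or they lie in three distinct arcs of the same parity, and then both
cocycles take the value $\omega(a,b,c)$.

In the remaining case we may assume that $i_z(b)=i_z(a)+3$. Shifting the
numbering by one exchanges the two systems of sectors and changes the sign of
$\eta_z$. Hence we may also assume that $i_z(a)=0$. The values on $(a,b,c)$
are now as follows.
\[\begin{array}{c|ccc}
i_z(c)&\delta\eta_z&\epsilon_z&\epsilon_z'\\ \hline
0\text{ or }3&0&0&0\\
1\text{ or }2&1&0&-1\\
4\text{ or }5&1&1&0
\end{array}\]
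This proves the lemma. \qed

\bigskip

{\bf Proposition 3.3:} {\it There is a $\Pi$-equivariant cocycle
$w:A^3\to C_1(Z)$ with $\partial w=\epsilon_\lambda-\epsilon_{\lambda'}$ and
$\|w(a,b,c)\|\leq5/2$ for all $a,b,c\in A$.}

{\it Proof:} Put $w=\delta u$, that is,
\[w(a,b,c)=u(a,b)+u(b,c)+u(c,a).\]
This is an equivariant cocycle with values in formal infinite chains. By
(\ref{boundary}) and Lemma 3.2 it satisfies
$\partial w=\epsilon_\lambda-\epsilon_{\lambda'}$. It vanishes if two of its
arguments coincide. We show that for pairwise distinct $a,b,c$ all but at
most five terms cancel.

No zero belongs to all three of the sets $Z(a,b)$, $Z(b,c)$, $Z(c,a)$. Let
$R$ be the set of zeros which belong to exactly one of them. If $z\in R$ then
$\delta\eta_z(a,b,c)\neq0$, so by Lemma 3.2 one of $\epsilon_z(a,b,c)$ and
$\epsilon_z'(a,b,c)$ is nonzero. Lemma 2.1 gives $|R|\leq2$.

Let $Z_a=Z(a,b)\cap Z(a,c)$, and define $Z_b$ and $Z_c$ in the same way. If
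$z\in Z_a$, then both $\ell(a,b)$ and $\ell(a,c)$ pass through $z$, and hence
both contain the ray from $z$ to $a$. By Lemma 3.1, $Z_a$ is therefore an
initial segment of both $Z(a,b)$ and $Z(a,c)$. Moreover, the terms which join
two consecutive points of $Z_a$ occur with the same coefficients in $u(a,b)$
and in $u(a,c)=-u(c,a)$. These terms cancel in $w(a,b,c)$. The same holds for
$Z_b$ and $Z_c$.

Since $b\neq c$, the initial segment $Z_a$ is not all of $Z(a,b)$. Likewise
$Z_b$ is a proper final segment of $Z(a,b)$. The bi-infinite sequence
$Z(a,b)$ is the disjoint union of $Z_a$, the finite set $R\cap Z(a,b)$, and
$Z_b$. It follows that $Z_a$ has a last element and $Z_b$ has a first
element, and that exactly $1+|R\cap Z(a,b)|$ terms of $u(a,b)$ lie between
them. Adding up over the three sides, we are left with $3+|R|\leq5$ terms,
each of norm $1/2$. \qed

\section{Multiplication by the Euler class}

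Let $1\to\Pi\to\Lambda\xrightarrow{p}\Gamma\to1$ be an extension as in
Theorem B. The group $\Lambda$ acts on $A$, and $\Gamma$ acts on the set of
principal laminations. We let $\Lambda$ act on $\Gamma$ by left translation
through $p$. Fix a point $a_*\in A$. We pull back cochains from $A$ to
$\Lambda$ by the orbit map $y\mapsto ya_*$ and keep their names. Thus $\omega$
is a $\Lambda$-invariant cocycle on $\Lambda$ which represents $\pm2e$.

Fix a principal lamination $\lambda_0$ and put $\lambda_x=x\lambda_0$ for
$x\in\Gamma$. The group $\Lambda$ acts freely on the set of pairs $(x,P)$
with $x\in\Gamma$ and $P\in T_{\lambda_x}$, because the stabilizer of $x$ is
$\Pi$. Hence we can choose maps $\varphi_x:T_{\lambda_x}\to\Lambda$ with
$\varphi_{yx}(yP)=y\varphi_x(P)$ for all $y\in\Lambda$. Define cocycles
\[\epsilon_x=(\varphi_x)_*\epsilon_{\lambda_x}:\Lambda^3\to C_0(\Lambda).\]
They satisfy
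$\epsilon_{yx}(yy_0,yy_1,yy_2)=y\,\epsilon_x(y_0,y_1,y_2)$.

\bigskip

{\bf Lemma 4.1:} {\it There are cocycles
$W_{x,x'}:\Lambda^3\to C_1(\Lambda)$, for $x,x'\in\Gamma$, whose values have
norm at most $7/2$, such that $\partial W_{x,x'}=\epsilon_x-\epsilon_{x'}$
and
\[W_{yx,yx'}(yy_0,yy_1,yy_2)=y\,W_{x,x'}(y_0,y_1,y_2)\qquad(y\in\Lambda).\]}

{\it Proof:} The stabilizer in $\Lambda$ of a pair $(x,x')$ is $\Pi$. It
therefore suffices to construct a $\Pi$-equivariant cocycle $W_{x,x'}$ for
one pair in each orbit, and to extend by equivariance.

If $\lambda_x\neq\lambda_{x'}$, identify $T_{\lambda_x}=Z=T_{\lambda_{x'}}$
as in (\ref{identify}) and let $w$ be the cocycle of Proposition 3.3. If
$\lambda_x=\lambda_{x'}$, let $Z=T_{\lambda_x}$ and $w=0$. In both cases
write $\epsilon_{\lambda_{x'}}=\sum_z\epsilon_z'\cdot z$ and put
\[W_{x,x'}=(\varphi_x)_*w+
\sum_{z\in Z}\epsilon_z'\cdot[\varphi_{x'}(z),\varphi_x(z)].\]
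Both summands are $\Pi$-equivariant cocycles. The first has norm at most
$5/2$ and boundary $\epsilon_x-(\varphi_x)_*\epsilon_{\lambda_{x'}}$. By
Lemma 2.1 the second has norm at most one, and its boundary is
$(\varphi_x)_*\epsilon_{\lambda_{x'}}-\epsilon_{x'}$. \qed

\bigskip

Let $C^q$ be the space of $\Pi$-invariant functions $\Lambda^{q+1}\to\R$. It
is a $\Gamma$-module, and the complex $(C^*,\delta)$ computes $H^*(\Pi,\R)$.
Let $\cZ\subset C^2$ be the Banach space of bounded cocycles, with the
supremum norm. The group $\Gamma$ acts on $\cZ$ by isometries. Evaluation on
the fundamental class is a $\Gamma$-invariant functional on $\cZ$. Since the
simplicial volume of $S$ equals $4g-4$, we have
\begin{equation}\label{fund}
|\langle f,[S]\rangle|\leq(4g-4)\|f\|\qquad(f\in\cZ).
\end{equation}

We extend cochains linearly, so that chains can be inserted as their first
arguments. For $f\in\cZ$ and $x,x'\in\Gamma$ define
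\begin{align*}
(H_xf)(y_0,y_1,y_2,y_3)&=f\bigl(\epsilon_x(y_0,y_1,y_2),y_2,y_3\bigr),\\
(V_{x,x'}f)(y_0,y_1,y_2)&=f\bigl(W_{x,x'}(y_0,y_1,y_2),y_2\bigr).
\end{align*}
The operators $H_x:\cZ\to C^3$ and $V_{x,x'}:\cZ\to C^2$ depend
$\Gamma$-equivariantly on $x$ and $(x,x')$. By Lemma 4.1 we have
$\|V_{x,x'}f\|\leq\frac72\|f\|$.

\bigskip

{\bf Lemma 4.2:} {\it For $f\in\cZ$ and $x,x'\in\Gamma$ we have
\[\delta H_xf=\omega\cup f\qquad\text{and}\qquad
\delta V_{x,x'}f=H_{x'}f-H_xf.\]}

{\it Proof:} For $s,t\in\Lambda$ consider the $1$-cochain
$f_s=f(s,\cdot,\cdot)$ and the $0$-cochain $f_{s,t}=f(s,t,\cdot)$. The
cocycle identity for $f$ says that
\[\delta f_s=f\qquad\text{and}\qquad\delta f_{s,t}=f_s-f_t.\]
Expand $\epsilon_x=\sum_s\epsilon_x^s\cdot s$ and
$W_{x,x'}=\sum_{s,t}W^{s,t}\cdot(s,t)$. The coefficients $\epsilon_x^s$ and
$W^{s,t}$ are real $2$-cocycles, and only finitely many of them are nonzero
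on any given triple. By (\ref{sum}) we have $\sum_s\epsilon_x^s=\omega$.
Since $H_xf=\sum_s\epsilon_x^s\cup f_s$, it follows that
\[\delta H_xf=\sum_s\epsilon_x^s\cup f=\omega\cup f.\]
Similarly $V_{x,x'}f=\sum_{s,t}W^{s,t}\cup f_{s,t}$. Using
$\partial(s,t)=t-s$ and $\partial W_{x,x'}=\epsilon_x-\epsilon_{x'}$ we
obtain
\[\delta V_{x,x'}f=\sum_{s,t}W^{s,t}\cup(f_s-f_t)
=\sum_s(\epsilon_{x'}^s-\epsilon_x^s)\cup f_s=H_{x'}f-H_xf.\]
This shows the lemma. \qed

\bigskip

For $x_0,x_1,x_2\in\Gamma$ define
\[\Theta(x_0,x_1,x_2)=V_{x_1,x_2}-V_{x_0,x_2}+V_{x_0,x_1}.\]
Lemma 4.2 shows that $\delta\Theta(x_0,x_1,x_2)f=0$ for all $f\in\cZ$. Thus
$\Theta$ is a $\Gamma$-equivariant $2$-cocycle on $\Gamma$ with values in the
bounded operators $\cZ\to\cZ$, and
\begin{equation}\label{theta}
\|\Theta(x_0,x_1,x_2)\|\leq21/2.
\end{equation}

To relate $\Theta$ to the Euler class we use the Hochschild--Serre double
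complex. Let $K^{k,q}$ be the space of all $\Gamma$-equivariant maps
$\Gamma^{k+1}\to C^q$; no boundedness is required here. Let $d$ be the
coboundary operator in the variables from $\Gamma$. It commutes with $\delta$,
and the total differential on $K^{k,q}$ is $D=d+(-1)^k\delta$. The
$\Lambda$-invariant cochains on $\Lambda$ are the constant maps in $K^{0,*}$,
and this inclusion identifies $H^*(\Lambda,\R)$ with the cohomology of the
total complex. Since $H^q(\Pi,\R)=0$ for $q>2$, the spectral sequence has an
edge homomorphism
\[H^{k+2}(\Lambda,\R)\to H^k(\Gamma,H^2(\Pi,\R))=H^k(\Gamma,\R),\]
and this is integration over the fibre (see \cite{Mo87}). In particular, if
$c\in K^{k,2}$ satisfies $dc=0$ and $\delta c=0$, then up to a sign
convention $p_![c]$ is represented by the cocycle
\begin{equation}\label{fibre}
(x_0,\dots,x_k)\mapsto\langle c(x_0,\dots,x_k),[S]\rangle.
\end{equation}

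For $c\in K^{k,q}$ let $\omega\cup c\in K^{k,q+2}$ be obtained by multiplying
each value of $c$ by $\omega$. As $\omega$ is a $\Lambda$-invariant cocycle
of even degree, this operation commutes with $D$. If $c\in K^{k,2}$ takes
values in $\cZ$, we also define $\Theta\cup c\in K^{k+2,2}$ by
\[(\Theta\cup c)(x_0,\dots,x_{k+2})=
\Theta(x_0,x_1,x_2)\,c(x_2,\dots,x_{k+2}).\]

\bigskip

{\bf Proposition 4.3:} {\it Let $k$ be even, and let $c\in K^{k,2}$ take
values in $\cZ$ and satisfy $dc=0$. Then $\Theta\cup c$ takes values in $\cZ$
and satisfies $d(\Theta\cup c)=0$. Moreover, $\omega\cup c$ and
$-\Theta\cup c$ are cohomologous in the total complex.}

{\it Proof:} Define $h\in K^{k,3}$ and $v\in K^{k+1,2}$ by
\begin{align*}
h(x_0,\dots,x_k)&=H_{x_0}\,c(x_0,\dots,x_k),\\
v(x_0,\dots,x_{k+1})&=V_{x_0,x_1}\,c(x_1,\dots,x_{k+1}).
\end{align*}
From $dc=0$ and the Leibniz rule we obtain $dv=\Theta\cup c$ and
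\[dh(x_0,\dots,x_{k+1})=(H_{x_1}-H_{x_0})\,c(x_1,\dots,x_{k+1}).\]
The first equation shows that $d(\Theta\cup c)=0$. By Lemma 4.2 we have
$dh=\delta v$ and $\delta h=\omega\cup c$. Since $k$ is even,
\[D(h+v)=dh+\delta h+dv-\delta v=\omega\cup c+\Theta\cup c.\]
This proves the proposition. \qed

\bigskip

{\it Proof of Theorem B:} Represent $\alpha$ by a bounded $\Lambda$-invariant
cocycle $f\in\cZ$. Let $c_0\in K^{0,2}$ be the constant map with value $f$,
and define inductively
\[c_n=-\Theta\cup c_{n-1}\in K^{2n,2}.\]
By Proposition 4.3, each $c_n$ takes values in $\cZ$, satisfies $dc_n=0$, and
is cohomologous to $\omega\cup c_{n-1}$. Multiplication by $\omega$ commutes
with $D$, so by induction $c_n$ is cohomologous to $\omega^n\cup f$. The
latter represents $\pm2^ne^n\cup\alpha$. By (\ref{fibre}), the class
$p_!(e^n\cup\alpha)$ is therefore represented, up to sign, by the cocycle
\begin{equation}\label{formula}
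2^{-n}\bigl\langle\Theta(x_0,x_1,x_2)\,\Theta(x_2,x_3,x_4)\cdots
\Theta(x_{2n-2},x_{2n-1},x_{2n})\,f,\ [S]\bigr\rangle.
\end{equation}
By (\ref{fund}) and (\ref{theta}) its absolute value is at most
$(21/4)^n(4g-4)\|f\|$. Taking the infimum over $f$ yields the theorem. \qed

\bigskip

{\it Proof of Theorem A:} Apply Theorem B to the extension (\ref{universal})
and to $\alpha=e$, which is represented by $\pm\omega/2$ and hence has norm
at most $1/2$. \qed

\section{Milnor--Wood inequalities}

An oriented $S$-bundle $E\to B$ over a connected complex $B$ has a monodromy
homomorphism $\pi_1(B)\to\Mod(S)$, and its characteristic classes
$\kappa_n(E)$ are the pull-backs of the classes $\kappa_n$. The Gromov norm
is submultiplicative under cup products. Theorem A and (\ref{duality})
therefore give the following.

\bigskip

{\bf Corollary 5.1:} {\it Let $E\to B$ be an oriented surface bundle with
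fibre of genus $g\geq2$ over a closed oriented manifold $B$ of dimension
$2n$. If $n_1,\dots,n_r\geq1$ and $n_1+\dots+n_r=n$, then
\[\bigl|\langle\kappa_{n_1}(E)\cup\dots\cup\kappa_{n_r}(E),[B]\rangle\bigr|
\leq6^n(2g-2)^r\,\|B\|.\]}

\bigskip

The classes $e$ and $\kappa_n$ are defined over $\Z$, and boundedness passes
to the integral classes.

\bigskip

{\bf Corollary 5.2:} {\it The class $\kappa_n\in H^{2n}(\Mod(S),\Z)$ is
represented by a cocycle with finitely many values. For every finite
connected simplicial complex $B$, only finitely many classes in
$H^{2n}(B,\Z)$ are of the form $\kappa_n(E)$ for an oriented $S$-bundle
$E\to B$.}

{\it Proof:} Let $k$ be an integral cocycle representing $\kappa_n$. By
Theorem A we can write $k=b+df$ with invariant real cochains $b$ and $f$,
where $b$ is bounded. The integral cocycle
\[k'=k-d\lfloor f\rfloor=b+d(f-\lfloor f\rfloor)\]
is bounded and represents the same integral class.

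Now order the vertices of $B$. Given a bundle $E\to B$, choose a map from the
vertices of the universal covering of $B$ to $\Mod(S)$ which is equivariant
for the monodromy. The pull-back of $k'$ descends to a simplicial cocycle on
$B$ which represents $\kappa_n(E)$. Its values are among the finitely many
values of $k'$, and there are only finitely many such cochains on $B$. \qed

\bigskip

{\bf Corollary 5.3:} {\it For $k\leq\frac23(g-1)$ the natural map
$H_b^k(\Mod(S),\R)\to H^k(\Mod(S),\R)$ is surjective.}

{\it Proof:} By the Madsen--Weiss theorem \cite{MW07} and Harer's stability
theorem with its improved range (see \cite{W13}), in these degrees
$H^k(\Mod(S),\R)$ is spanned by monomials in the classes $\kappa_n$. They are
bounded by Theorem A. \qed

\bigskip

We conclude by showing that the bound in Theorem A has the correct order of
growth in the genus.

\bigskip

{\bf Proposition 5.4:} {\it For every $n\geq1$ there is a number $c(n)>0$
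such that $\|\kappa_n\|\geq c(n)(2g-2)$ for infinitely many genera $g$.}

{\it Proof:} By \cite{Mi86,Mo87} we can choose a genus $g$ for which
$\kappa_n\neq0$. Since $p_!(e\cup p^*\kappa_n)=(2-2g)\kappa_n$, the class
$p^*\kappa_n\in H^{2n}(\Aut(\Pi),\R)$ is nonzero. By Thom's theorem there are
a closed connected oriented $2n$-manifold $B$ and a homomorphism
$\pi_1(B)\to\Aut(\Pi)$ such that the associated bundle $E\to B$ satisfies
$\langle\kappa_n(E),[B]\rangle\neq0$. Its total space has fundamental group
$\Pi\rtimes\pi_1(B)$, and $\|B\|>0$ by Corollary 5.1.

The group $\Pi$ has characteristic subgroups $\Pi'$ of arbitrarily large
finite index $m$. The subgroup $\Pi'\rtimes\pi_1(B)$ defines an $m$-fold
covering $E'\to E$. This is again a surface bundle over $B$, and its fibre
has genus $g'$ with $g'-1=m(g-1)$. The vertical tangent bundle of $E'$ is the
pull-back of the vertical tangent bundle of $E$, and hence
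\[\langle\kappa_n(E'),[B]\rangle=m\,\langle\kappa_n(E),[B]\rangle.\]
By (\ref{duality}), the norm of $\kappa_n$ in genus $g'$ is at least
$m\,|\langle\kappa_n(E),[B]\rangle|/\|B\|$. \qed

\bigskip

{\bf Remark:} The proof of Theorem B uses that $\alpha$ has degree two. We do
not know whether $p_!(e\cup\alpha)$ is bounded for bounded classes $\alpha$
of every degree, that is, whether the Becker--Gottlieb transfer of a surface
bundle preserves boundedness.

\begin{thebibliography}{MW07}

\bibitem[BH99]{BH99} M.~Bridson, A.~Haefliger, {\it Metric spaces of
non-positive curvature}, Springer, Berlin, 1999.

\bibitem[BF26]{BF26} M.~Bucher, R.~Frigerio, {\it Cup products with volume
classes in bounded cohomology}, arXiv:2611.32555.

\bibitem[BM18]{BM18} M.~Bucher, N.~Monod, {\it The cup product of bounded
cohomology classes}, Bull. Lond. Math. Soc. 50 (2018).

\bibitem[F17]{F17} R.~Frigerio, {\it Bounded cohomology of discrete groups},
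Math. Surveys Monogr. 227, Amer. Math. Soc., 2017.

\bibitem[GM91]{GM91} F.~Gardiner, H.~Masur, {\it Extremal length geometry of
Teichm\"uller space}, Complex Variables Theory Appl. 16 (1991), 209--237.

\bibitem[Gr82]{Gr82} M.~Gromov, {\it Volume and bounded cohomology}, Publ.
Math. IH\'ES 56 (1982), 5--99.

\bibitem[Gu16]{Gu16} F.~Gu\'eritaud, {\it Veering triangulations and
Cannon--Thurston maps}, J. Topol. 9 (2016), 957--983.

\bibitem[H05]{H05} U.~Hamenst\"adt, {\it Bounded cohomology, cross ratios and
cocycles}, arXiv preprint, August 2005.

\bibitem[He20]{He20} N.~Heuer, {\it Cup product in bounded cohomology of the
free group}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 21 (2020).

\bibitem[K98]{K98} D.~Kotschick, {\it Signatures, monopoles and mapping class
groups}, Math. Res. Lett. 5 (1998), 227--234.

\bibitem[L83]{L83} G.~Levitt, {\it Foliations and laminations on hyperbolic
surfaces}, Topology 22 (1983), 119--135.

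\bibitem[MW07]{MW07} I.~Madsen, M.~Weiss, {\it The stable moduli space of
Riemann surfaces: Mumford's conjecture}, Ann. of Math. 165 (2007), 843--941.

\bibitem[Mi86]{Mi86} E.~Miller, {\it The homology of the mapping class
group}, J. Differential Geom. 24 (1986), 1--14.

\bibitem[MS04]{MS04} N.~Monod, Y.~Shalom, {\it Cocycle superrigidity and
bounded cohomology for negatively curved spaces}, J. Differential Geom. 67
(2004), 395--455.

\bibitem[Mo87]{Mo87} S.~Morita, {\it Characteristic classes of surface
bundles}, Invent. Math. 90 (1987), 551--577.

\bibitem[Mo88]{Mo88} S.~Morita, {\it Characteristic classes of surface
bundles and bounded cohomology}, in: A f\^ete of topology, Academic Press,
Boston, 1988, 233--257.

\bibitem[Mu83]{Mu83} D.~Mumford, {\it Towards an enumerative geometry of the
moduli space of curves}, in: Arithmetic and geometry II, Birkh\"auser,
Boston, 1983, 271--328.

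\bibitem[W13]{W13} N.~Wahl, {\it Homological stability for mapping class
groups of surfaces}, in: Handbook of moduli III, International Press, 2013,
547--583.

\end{thebibliography}

\end{document}
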